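\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\N}{\mathbf N}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wh}{\widehat}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\Or}{\mathrm O}
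\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{On the Frobenius traces and fields of elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a non-CM elliptic curve over a number field. We show unconditionally that any given integer is the Frobenius trace of $E$ at $O(X^{3/4+\varepsilon})$ places of norm at most $X$. This extends the exponent of Elkies' bound for supersingular primes to every trace, and improves on the exponent $4/5$ that Murty--Murty--Saradha obtained under the GRH. We also show that a given Frobenius field occurs at $O(X^{5/6+\varepsilon})$ such places. The proof uses no $L$-functions. It extrapolates the zeros of an auxiliary modular form along abelian varieties isogenous to a high power of $E$.
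\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At a place of good reduction, the Frobenius endomorphism of an elliptic curve has two basic invariants: its trace, and the field it generates. For a non-CM curve over $\Q$, Lang and Trotter \cite{LT} conjectured that either invariant takes a given value at $O(X^{1/2}/\log X)$ primes up to $X$.

The known upper bounds rest on the Chebotarev or the Sato--Tate theorem, so their strength depends on the zeros of $L$-functions. An example is the bound of Burungale--Hida--Lai \cite{BHL} for Frobenius fields, which saves a power of $X$ under the generalized Riemann hypothesis (GRH). The exception is trace zero, for which Elkies \cite{El} obtained $O(X^{3/4})$ by a Diophantine argument. That argument needs the extra endomorphisms of a supersingular curve.

This paper gives a Diophantine argument that also works at ordinary places. It yields the exponent $3/4$ for every trace (see Theorem~\ref{thmA}) and $5/6$ for every Frobenius field (see Theorem~\ref{thmB}).

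\subsection*{Main results}
Let $K$ be a number field, $\overline K$ an algebraic closure and $G_K$ its absolute Galois group. Let $E$ be an elliptic curve over $K$ without CM over $\overline K$. All places $v$ of $K$ counted below are finite places of good reduction. Write $\N v$ for the norm of $v$ and $\pi_v$ for the Frobenius endomorphism of the reduction, and put
\[
 a_v=\pi_v+\overline\pi_v,\qquad F(E,v)=\Q(\pi_v).
\]

\begin{thm}\label{thmA}
For every $\varepsilon>0$, every integer $t$ and every $X\geq2$,
\[
 |\{v\,|\,\N v\leq X,\ a_v=t\}|\ll_{E,K,\varepsilon}X^{\frac34+\varepsilon}.
\]
More generally, for every finite arithmetic progression $\cT\subset\Z$,
\[
 |\{v\,|\,\N v\leq X,\ a_v\in\cT\}|\ll_{E,K,\varepsilon}X^{\frac34+\varepsilon}\,|\cT|^{\frac12}.
\]
\end{thm}

For $K=\Q$ and $t=1$ this bounds the number of anomalous primes. The second estimate saves a power of $X$ as soon as $\cT$ is shorter than the Hasse interval by a power of $X$. Taking $\cT$ to be an interval or a residue class gives the following.

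\begin{cor}
Let $0\leq\eta\leq\frac12$ and $1\leq m\leq X^{1/2}$. Among the places with $\N v\leq X$,
\begin{enumerate}
\item $O_{E,K,\varepsilon}(X^{1-\eta/2+\varepsilon})$ satisfy $|a_v|\leq(\N v)^{1/2-\eta}$;
\item $O_{E,K,\varepsilon}(X^{1+\varepsilon}m^{-1/2})$ have $a_v$ in a given residue class modulo $m$.
\end{enumerate}
\end{cor}

The second main result concerns Frobenius fields.

\begin{thm}\label{thmB}
For every $\varepsilon>0$, every imaginary quadratic field $M$ of discriminant $\Delta_M$ and every $X\geq2$,
\[
 |\{v\,|\,\N v\leq X,\ F(E,v)\cong M\}|\ll_{E,K,\varepsilon}X^{\frac56+\varepsilon}\,|\Delta_M|^{-\frac16}.
\]
\end{thm}

Both theorems follow from one statement about endomorphisms of reductions. For a place $\fP$ of $\overline K$ of good reduction, let $E_\fP$ be the reduction. An endomorphism $\alpha$ of $E_\fP$ acts on the tangent line by a scalar $\Lie(\alpha)$ in the residue field.

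\begin{thm}\label{thmC}
Let $1\leq s\leq r\leq2$, let $X\geq2$ and let $B_1,\dots,B_r\in[1,X]$. Let
\[
 l_j(z)=l_{j0}z_0+\dots+l_{jr}z_r\qquad(1\leq j\leq s)
\]
be linearly independent forms. Assume that their coefficients are integers of a number field of degree at most $2$, with all conjugates of absolute value at most $X$.

Let $\cP$ be a finite set of primes. For each $p\in\cP$, suppose given a place $\fP_p|p$ of $\overline K$ of good reduction, a non-zero $\alpha_p\in\End(E_{\fP_p})$ of trace zero and degree at most $X$, and a vector $k_p\in\Z^r$ with $|k_{p,i}|\leq B_i$. Assume that
\begin{enumerate}
\item[(a)] $l_j(\Lie(\alpha_p),k_p)\equiv0\pmod{\fP_p}$ for all $j$ and all $p\in\cP$;
\item[(b)] no proper subspace of $\Q^r$ contains $k_p$ for more than half of the $p\in\cP$.
\end{enumerate}
Then for every $\varepsilon>0$,
\[
 |\cP|\ll_{E,K,\varepsilon}\big(X^{\frac32}B_1\cdots B_r\big)^{\frac1{s+1}}X^\varepsilon .
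\]
\end{thm}

The link with Frobenius is that $\alpha=\overline\pi_v-\pi_v$ satisfies $\Lie(\alpha)=a_v$.

\begin{remark}
The exponent in Theorem~\ref{thmC} cannot be lowered in general. Take $K=\Q$, $r=s=1$, $l_1=z_0-z_1$, $k_p=a_p$ and $B_1=X^{1/2}$. Then $\cP$ may consist of all ordinary primes up to $X/4$, and the bound is $X^{1+\varepsilon}$.
\end{remark}

\subsection*{About the proof}
The argument has the shape of a transcendence proof: an auxiliary function, an extrapolation and a zero estimate. We sketch it for a fixed trace $t$.

The trace zero endomorphisms of $H_1(E)$ form a quadratic space of signature $(1,2)$. We add to it a positive definite space of very large dimension $w$, with trivial Galois action. By the Kuga--Satake construction, each unimodular lattice in the sum gives an abelian variety $A$ isogenous to a power of $E$. We equip $A$ with an endomorphism $\nu$ of $\Lie A$ that depends on $t$.

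About $I^w$ of these lattices contain a given sublattice $\Lambda_0$ of index $I$ in the original space, while the pairs $(A,\nu)$ move in $2w$ dimensions. Siegel's lemma therefore provides a modular form of degree about $I^{1/2}$ that vanishes at all of them. We take $I\approx X^{3/2}$, which is the source of the exponent $3/4$.

Modulo a prime $p\leq X$, the endomorphism $\overline\pi-\pi$ supplies one more algebraic vector. Reflections involving this vector identify the reductions of different $A$. If $a_p=t$, they also respect $\nu$, up to sign. The main point is that, for $w$ large, almost every lattice containing a slightly smaller $\Lambda_1\subset\Lambda_0$ is a reflection of a lattice containing $\Lambda_0$ (cf.~Proposition~\ref{prop:descent}).

If the primes with $a_p=t$ outnumber the degree of the form by a small power of $X$, the product formula then forces the form to vanish on almost all of the larger family. After a bounded number of steps this contradicts a zero estimate (cf.~Proposition~\ref{prop:nonvanishing}). Two features are worth noting.
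\begin{itemize}
\item Any loss of a power of $X$ is harmless if the exponent does not depend on $w$. This keeps all the lattice counts elementary.
\item The absence of CM is used once. By Serre's open image theorem, the Galois conjugates of $\overline\pi-\pi$ span the original space modulo an auxiliary prime.
\end{itemize}

Several ingredients are classical. The outline is that of Schneider's method, and extrapolation by congruences at many primes goes back to Dobrowolski \cite{Do}. Enlarging a lattice by a definite one in the Kuga--Satake construction \cite{KS} is a familiar device (cf.~\cite{MP}), and our use of four squares is modelled on Zarhin's trick. Lemma~\ref{lm:tube} is a variant of estimates of Donnelly--Fefferman \cite{DF}.

\subsection*{Prior work and prospects}
We describe the case $K=\Q$. The first bounds are due to Serre \cite{S2}. For $t\neq0$, the strongest published unconditional bound is $X(\log\log X)^2/(\log X)^2$, by Thorner--Zaman \cite{TZ}. They also obtain $X\log\log X/(\log X)^2$ for a Frobenius field.

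Under the GRH for Dedekind zeta functions, the exponent $4/5$ is due to Murty--Murty--Saradha \cite{MMS} for traces and to Cojocaru--David \cite{CD} for fields. Zywina \cite{Z} improved the logarithmic factors. The bound of \cite{BHL} covers abelian varieties of any dimension, and has exponent $9/10$ in dimension one. For $t\neq0$, the exponent $3/4$ was known under the GRH for all symmetric power $L$-functions of $E$ \cite{RT}. The exponent $2/3$ follows from the GRH, Artin's conjecture and a pair correlation conjecture \cite{MMW}.

Zero-free half-planes for Dedekind zeta functions have recently been announced \cite{CT,Li}, and they give a Chebotarev theorem with a power saving \cite{FSW}. The full GRH for these functions is claimed in \cite{ERH}. None of this is used here. The exponent of Theorem~\ref{thmA} is smaller than the one known under that GRH. The exponent of Theorem~\ref{thmB} is not: it lies between those of \cite{CD} and \cite{BHL}.

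The closest earlier arguments are Diophantine. Elkies' bound \cite{El} combines an idea of Murty with a theorem of Kaneko. Wang \cite{W} bounds the number of primes with a given Frobenius field at which the conductor of the endomorphism ring is at most $2p^\delta$, for $\delta<1/2$. Both estimate values of class polynomials at $j(E)$, which gives nothing for the full set of ordinary primes in question.

We do not reach the conjectured exponent $1/2$, and we treat only elliptic curves. Abelian varieties with real or quaternionic multiplication also carry quadratic spaces of rank three, and seem the natural next case.

\subsection*{Plan}
Section~\ref{s:back} attaches abelian varieties to lattices and studies their heights and reductions. Section~\ref{s:lat} contains the lattice counts, and section~\ref{s:zero} the zero estimate. The main theorems are proved in section~\ref{s:main}.

\section{Backdrop}\label{s:back}

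For a symmetric bilinear form we write $Q(x)=\pair{x,x}$, and $s_y$ denotes the reflection in a vector $y$. A lattice is integral if the bilinear form is. Duals are denoted by $\vee$, and $\wh\Lambda=\Lambda\otimes\wh\Z$.

Fix $1\leq s\leq r\leq2$ and integers $w\geq2$ and $n_0\geq w+8$. Until the end of section~\ref{s:zero}, implied constants depend only on $E$, $[K:\Q]$ and $n_0$.

\subsection{A Clifford module}
Fix an embedding $\overline K\subset\C$ and a basis of $H=H_1(E(\C),\Z)$. Let $V$ be the lattice spanned by the anticommuting matrices
\[
 x_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
 x_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
 x_3=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
with $Q=\det$. It is unimodular of signature $(1,2)$, and it contains $2x$ for every $x\in\End H$ of trace zero. The products $x_ix_j$ span $\Z+V$, which contains $2\End H$, and $x_1x_2x_3=-1$.

Give $\Z^r$ and $W_n=\Z^n$ the standard positive definite forms. Let $e_1,\dots,e_r$ be the standard basis of $\Z^r$. For $n\leq n_0$ put
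\[
 U=V\oplus\Z^r,\qquad L_n=U\oplus W_n\subset L_{n_0}.
\]

Let $\Sigma$ be the Clifford algebra over $\Z$ of $\Z\gamma\oplus\Z^r\oplus W_{n_0}$, where $\gamma^2=-1$. Declare its monomial basis orthonormal. Left multiplication by a generator is a signed permutation matrix. It is skew-symmetric for $\gamma$ and symmetric for the other generators.

Let $A_0=E\otimes\Sigma\cong E^g$, with the product polarization. Its homology is $T=H\otimes\Sigma$, with symplectic form $\psi$. We embed $L_{n_0}$ in $\End T$ by
\[
 x\mapsto x\otimes\gamma\quad(x\in V),\qquad y\mapsto1\otimes y\quad(y\in\Z^r\oplus W_{n_0}).
\]
From now on, products of vectors are taken in $\End T$. Every vector $y$ is self-adjoint for $\psi$ and satisfies $y^2=Q(y)$. So a non-isotropic $y$ is a symplectic similitude with multiplier $Q(y)$, and conjugation by $y$ acts on vectors as $-s_y$.

Put $e_0=1\otimes\gamma$, which is the product of the three basis vectors of $V$. The elements $e_0,\dots,e_r$ and those of $W_{n_0}$ are endomorphisms of $A_0$ defined over $K$. Each $e_i$ anticommutes with $W_{n_0}$.

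\subsection{Abelian varieties attached to lattices}

\begin{defn}
An \emph{$n$-lattice} is a lattice $L=h\wh L_n$ with $h\in\Or(L_n)(\Af)$. Two $n$-lattices are \emph{equivalent} if they differ by an element of $\Or(W_n)(\Q)$. For $\Lambda\subset U$ of finite index, $\cL_n(\Lambda)$ is the set of equivalence classes of $n$-lattices containing $\Lambda$.
\end{defn}

We regard an $n$-lattice $L$ as the $n_0$-lattice $L\oplus\wh\Z^{n_0-n}$ when convenient. Write the latter as $h\wh L_{n_0}$, and write each component $h_\ell$ as a product of reflections. Let $u_\ell$ be the product of the corresponding vectors. Up to a scalar, $u_\ell$ depends only on $h_\ell$. For odd $\ell$, the group $\Or(L_{n_0})(\Z_\ell)$ is generated by reflections in vectors of unit norm \cite[92:4]{OM}. So we may scale the $u_\ell$ to form an adelic similitude $u$.

The lattice $u\wh T$ is stable under $L$. It defines an abelian variety $A$ over $\overline K$ with a quasi-isogeny to $A_0$, and a positive rational multiple of $\psi$ is a principal polarization of $A$. The quasi-isogeny identifies $\Lie A$ with $\Lie A_0$.

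Fix a tuple $\nu=(\nu_1,\dots,\nu_s)$ of linearly independent elements of $\bigoplus_{i=0}^r\mathcal O_Ke_i$. They act on $\Lie A$.

\begin{defn}
Let $\cY(L)$ be the set of isomorphism classes of triples $y=(A,\iota,\pm\nu)$. Here $A$ is any principally polarized abelian variety obtained from $L$ as above, $\iota$ is any level $3$ structure, and $\pm\nu$ is viewed in $\End(\Lie A)^s$.
\end{defn}

We have $|\cY(L)|\ll1$. Indeed, $L$ determines $u_\ell T_\ell$ up to homothety for odd $\ell$. For $\ell=2$ it leaves a bounded number of homothety classes, since $\Or(L_{n_0})(\Z_2)$ is compact. Homotheties do not change the triple.

Moreover, $\cY(L)$ depends only on the equivalence class of $L$. This is because a non-zero $\omega\in W_{n_0,\Q}$ is a quasi-isogeny of $A_0$ that scales $\psi$ and conjugates $\nu$ to $-\nu$.

\begin{lm}\label{lm:size}
Suppose that $mU\subset L$ with $m\geq2$, and let $y=(A,\iota,\pm\nu)\in\cY(L)$. Then $y$ is defined over $K_m=K(E[6m^2])$, each $m^3e_i$ is an endomorphism of $A$, and the stable Faltings height of $A$ is at most $O(\log m)$.
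\end{lm}
\begin{proof}
The lattice $T'=u\wh T$ is stable under products of elements of $mU$. So it is stable under $m^3e_i$ and under $2m^2\End(H)\otimes1$. The group $G_K$ acts through $\GL(\wh H)\otimes1$. An element congruent to $1$ modulo $6m^2$ therefore preserves $T'$ and acts trivially on $T'/3T'$. This proves the first two assertions.

The lattice $T''=(\End(H)\otimes1)T'$ satisfies $2m^2T''\subset T'\subset T''$. It has the form $\wh H\otimes\Sigma'$ for a lattice $\Sigma'\subset\Sigma_\Q$. Hence $A$ has an isogeny to $E^g$ of degree at most $(2m^2)^{2g}$, which bounds its height.
\end{proof}

\subsection{Modular forms}
We use the following facts on the moduli scheme of $g$-dimensional principally polarized abelian varieties with level $3$ structure (cf.~\cite[Chapters IV and V]{FC}). Let $\underline\omega$ be the determinant of the Hodge bundle. Consider cusp forms over $\Q$ with values in $\underline\omega^k$ or in $\Hom(\End\Lie,\underline\omega^k)$.
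\begin{itemize}
\item For $k$ large, they span the first order jets at every complex point, since $\underline\omega$ is ample on the minimal compactification.
\item Their Hodge norms are bounded.
\item After multiplication by a positive integer, such a form takes integral values on every semistable abelian variety over a number field. Indeed, it extends to the generic fibre of a proper model over $\Z$ that carries a semi-abelian scheme.
\end{itemize}

Fix such integral forms of the same weight: $f_0,\dots,f_w$ of the first kind and $f'_1,\dots,f'_w$ of the second. They will be chosen in Lemma~\ref{lm:submersion}, independently of $\nu$. For $y=(A,\iota,\pm\nu)$ put
\[
 \theta(y)=\Big(f_0(A,\iota),\dots,f_w(A,\iota),\ \big(f_i'(A,\iota)(\pm\nu_j)\big)_{i\leq w,\,j\leq s}\Big).
\]
This vector has $(s+1)w+1$ entries in the line $\underline\omega_A^k$. For a homogeneous polynomial $\Phi$ of degree $D$ with integer coefficients, put $\Phi(y)=\Phi(\theta(y))\in\underline\omega_A^{kD}$. Let $\|\Phi\|$ be the sum of the absolute values of the coefficients.

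\begin{lm}\label{lm:Liouville}
In the setting of Lemma~\ref{lm:size}, suppose that all conjugates of the coefficients of $\nu$ have absolute value at most $m^2$.
\begin{enumerate}
\item If $\theta(y)\neq0$, its projective logarithmic height is $O(\log m)$.
\item If $\Phi(y)\neq0$, then
\[
 \frac1{[K_m:\Q]}\sum_{\mathfrak p}\log\N\mathfrak p\ll D\log m+\log\|\Phi\|.
\]
The sum is over the primes $\mathfrak p\nmid6m$ of $K_m$ at which $E$ has good reduction and $\Phi(y)$ reduces to zero.
\end{enumerate}
\end{lm}
\begin{proof}
Pass to an extension over which $A$ is semistable. By Lemma~\ref{lm:size}, the entries of $m^3\theta(y)$ are integral sections of $\underline\omega_A^k$. At each complex place, the Riemann form of $A$ is a multiple of that of $A_0$, so each $e_i$ has operator norm $1$. These sections thus have norms at most $m^{O(1)}$. The normalized Arakelov degree of $\underline\omega_A$ is the Faltings height, so (1) follows. For (2), compute the degree of $\underline\omega_A^{kD}$ using the non-zero integral section $m^{3D}\Phi(y)$.
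\end{proof}

\subsection{Congruences}
Say that an $n$-lattice is \emph{standard at $p$} if its $p$-component is $L_n\otimes\Z_p$.

\begin{lm}\label{lm:cong}
Let $\fP$ be a place of $\overline K$ of good reduction above $p>3$, and let $\beta\in\End(E_\fP)\otimes\Z_{(p)}$ have trace zero. Let $\lambda=\lambda_V+\lambda'$, where $\lambda'\in(\Z^r\oplus W_n)\otimes\Z_{(p)}$, and where $\lambda_V\in V\otimes\Af$ is integral at $p$ and is the matrix of $\beta$ at every $\ell\neq p$. Suppose that
\begin{enumerate}
\item $Q(\lambda)$ is a positive integer prime to $p$;
\item $\Lie(\beta)e_0+\lambda'$ anticommutes with each $\nu_j$ modulo $\fP$.
\end{enumerate}
If the $n$-lattice $L$ is standard at $p$, then every point of $\cY(L)$ has the same reduction at $\fP$ as some point of $\cY(s_\lambda L)$.
\end{lm}
\begin{proof}
Let $A$ be attached to $u\wh T$. After scaling by a power of $p$, we may assume that $u_pT_p=T_p$. The lattice $\lambda u\wh T$ has the same $p$-component, and it defines an abelian variety $A'$ attached to $s_\lambda L$. Both $A$ and $A'$ are related to $A_0$ by quasi-isogenies prime to $p$. Hence the Lie algebras of their reductions are both identified with $\Lie(E_\fP)\otimes\Sigma$.

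The element $\beta\otimes\gamma+\lambda'$ lies in $\End(E_\fP\otimes\Sigma)\otimes\Z_{(p)}$. It is self-adjoint with square $Q(\lambda)$, and it acts as $\lambda$ on the Tate modules away from $p$. So it induces an isomorphism of principally polarized abelian varieties between the reductions of $A$ and $A'$. Its differential is $\Lie(\beta)e_0+\lambda'$, which carries $\nu$ to $-\nu$. Finally, transport the level structure.
\end{proof}

\section{Results on quadratic lattices}\label{s:lat}

Let $\Lambda\subset U$ have finite index $I$, and let $2\leq n\leq n_0$.

\subsection{Counting}
For an $n$-lattice $L\supset\Lambda$, put $U_L=L\cap U_\Q$ and $W_L=L\cap W_{n,\Q}$. These are integral lattices. Since $L$ is self-dual, $L/(\wh U_L\oplus\wh W_L)$ is the graph of an isomorphism
\begin{equation}\label{eq:glue}
 U_L^\vee/U_L\cong W_L^\vee/W_L .
\end{equation}
In particular, $W_L$ has covolume $I/[U_L:\Lambda]$.

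\begin{defn}
For $R\geq1$, the class of $L$ in $\cL_n(\Lambda)$ is \emph{$R$-good} if $U_L=\Lambda$ and every non-zero vector of $W_L^\vee$ has length at least $1/R$.
\end{defn}

\begin{prop}\label{prop:count}\leavevmode
\begin{enumerate}
\item We have $|\cL_n(\Lambda)|\ll I^{n+20}$.
\item If every prime factor of $I$ is at least $R$, then all but $O(I^{n+21}R^{-n})$ classes in $\cL_n(\Lambda)$ are $R$-good.
\end{enumerate}
\end{prop}
\begin{proof}
The group $\Lambda^\vee/\Lambda$ has order $I^2$, and its subquotients are generated by five elements. So there are at most $I^{10}$ choices for $U_L$. Given $U_L$ and $W_L$, there are at most $I^{10}$ choices for \eqref{eq:glue}. It remains to count the lattices $W_L$ up to $\Or(W_n)(\Q)$.

The maximal lattices of $W_{n,\Q}$ on which $Q$ is $\Z$-valued form one genus \cite[91:2]{OM}. We may therefore assume that $W_L$ lies in one of finitely many fixed lattices $W^*$, with index $O(I/[U_L:\Lambda])$. A lattice of rank $n$ has $O(Z^n)$ sublattices of index at most $Z$, by the Hermite normal form. By duality the same holds for overlattices. This proves (1).

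If $U_L\neq\Lambda$, then $[U_L:\Lambda]$ divides $I^2$ and so is at least $R$. This leaves $O((I/R)^n)$ choices for $W_L$.

Now suppose that $z\in W_L^\vee$ satisfies $0<|z|<1/R$. Let $t\ll I$ be its order modulo $W^{*\vee}$. Then $tz$ is a non-zero vector of $W^{*\vee}$ of length less than $t/R$, so there are $O((t/R)^n)$ choices for $z$. The lattice $W_L^\vee$ contains $W^{*\vee}+\Z z$ with index $O(I/t)$, which leaves $O((I/t)^n)$ choices. Summing over $t$ gives (2).
\end{proof}

\subsection{Descent by reflections}
Assume that $n+4\leq n_0$. Let $\Lambda\subset\Lambda'\subset U$, with $[\Lambda':\Lambda]=q$ prime, and let $p\nmid2I$ be a prime. Let $R$ be large in terms of $n_0$. Suppose that $\xi\in U\otimes\Af$ satisfies
\begin{equation}\label{eq:xi}
 \pair{\wh\Lambda',\xi}=\wh\Z,\qquad
 \wh\Lambda=\{x\in\wh\Lambda'\,|\,\pair{x,\xi}\in q\wh\Z\},\qquad
 Q(\xi)\in\Q\cap(0,R^{-4}].
\end{equation}

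Every class in $\cL_n(\Lambda)$ has a representative that is standard at $p$. Indeed, the $p$-component of a representative is the sum of $U\otimes\Z_p$ and a self-dual lattice in $W_n\otimes\Q_p$. All such lattices are isometric, and $\Or(W_n)(\Q)$ is dense in $\Or(W_n)(\Q_p)$. Fix one such representative $L$ of each class, and put $L^+=L\oplus\wh\Z^4$.

Call a vector $\lambda$ \emph{admissible} for $L$ if
\[
 \lambda=-b\xi+\omega,\qquad Q(\lambda)=2b,\qquad s_\lambda L^+\supset\Lambda',
\]
where $b$ is a positive integer prime to $p$ and $\omega\in W_{n+4}\otimes\Z_{(p)}$.

\begin{prop}\label{prop:descent}
Let $\cE\subset\cL_{n+4}(\Lambda')$. For all but $O(|\cE|\,q^{n+4}I^5)$ of the $R$-good classes in $\cL_n(\Lambda)$, there is an admissible $\lambda$ such that the class of $s_\lambda L^+$ is not in $\cE$.
\end{prop}
\begin{proof}
Write $Q(\xi)=\varrho^{-2}$. Since $\xi\in\wh\Lambda^\vee$, the number $I^2Q(\xi)$ is a positive integer. Thus $R^2\leq\varrho\leq I$. Fix an integer $b$ prime to $p$ with $0\leq\varrho^2-b<2$. Then
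\begin{equation}\label{eq:b}
 2b-b^2\varrho^{-2}=\varrho^2-(\varrho^2-b)^2\varrho^{-2}\in[\varrho^2/2,\varrho^2].
\end{equation}
Fix also $a\in\wh\Lambda'$ with $\pair{a,\xi}=1$. We count certain pairs $(L,\lambda)$ in two ways.

\emph{Each good lattice has many admissible vectors.} Let $L$ be $R$-good. The vector $a-b\xi$ lies in $\wh\Lambda^\vee$. By \eqref{eq:glue}, the $\omega_0\in W_{n,\Q}$ with
\[
 a-b\xi+\omega_0\in L
\]
form a coset of $W_L$ in $W_L^\vee$. They are integral at $p$. By the transference theorem \cite[Chapter XI]{Ca}, the covering radius of $W_L$ is $O(R)$, hence at most $\varrho/4$. As $W_L$ has covolume $I$, the coset contains $\gg\varrho^n/I$ vectors of length at most $\varrho/2$.

For each of them, consider
\[
 2b-b^2\varrho^{-2}-Q(\omega_0)=Q(a)-Q(a-b\xi+\omega_0).
\]
The left side is rational, and it is positive by \eqref{eq:b}. The right side lies in $\wh\Z$. So this number is a positive integer, and we choose $\omega_1\in\Z^4$ of that norm. Put $\lambda=-b\xi+\omega_0+\omega_1$. Then $Q(\lambda)=2b$ and $a+\lambda\in L^+$. For $x\in\wh\Lambda'$ we have
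\[
 s_\lambda x=x+\pair{x,\xi}\lambda=\big(x-\pair{x,\xi}a\big)+\pair{x,\xi}(a+\lambda).
\]
The first term lies in $\wh\Lambda$ by \eqref{eq:xi}, so $s_\lambda x\in L^+$. Hence $\lambda$ is admissible. Since $qa\in\wh\Lambda$, we also have $q\lambda\in L^+$, and therefore
\begin{equation}\label{eq:qlambda}
 q\lambda\in s_\lambda L^+ .
\end{equation}

\emph{Each target is reached by few pairs.} Fix an $(n+4)$-lattice $L'$. Consider the pairs $(L,\lambda)$ just constructed for which $hs_\lambda L^+=L'$ for some $h\in\Or(W_{n+4})(\Q)$. Write $h\lambda=-b\xi+\omega'$. Then $|\omega'|\leq\varrho$ by \eqref{eq:b}. By \eqref{eq:qlambda}, any two values of $q\omega'$ differ by an element of the integral lattice $W_{L'}$. So $h\lambda$ takes $O((q\varrho)^{n+4})$ values.

Fix one of these values. It determines the lattice $hL^+=s_{h\lambda}L'$. The images under $h$ of the last four basis vectors are vectors of norm one in the definite integral lattice $W_{hL^+}$, so there are $O(1)$ choices for them. Their orthogonal complement determines the class of $L$, and hence $L$ itself. Then $h$ is determined up to an automorphism of $W_{L^+}$, which leaves $O(1)$ choices for $h$ and for $\lambda$.

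Thus $O(|\cE|(q\varrho)^{n+4})$ pairs lead to $\cE$. Each exceptional good class accounts for $\gg\varrho^n/I$ of them. The proposition follows, since $\varrho\leq I$.
\end{proof}

\section{A zero estimate}\label{s:zero}

Put $n=w+8$. In this section we show that a polynomial of degree $D$ is non-zero at many points of $\cL_n(\Lambda)$, once $\Lambda$ is divisible by an integer somewhat larger than $D^2$. It is essential that the exponent $2$ does not depend on $w$.

\subsection{Complex points}
Let $y_0\in V_\R$ be the complex structure of $H_\R$, so that $Q(y_0)=1$. Complete it to an orthogonal basis $y_0,y_1,y_2$ with $Q(y_1)=Q(y_2)=-1$. With a suitable sign for $y_2$, the complex structure of $T_\R$ is $J=y_1y_2$. Then $e_0=-Jy_0$.

Let $\varphi:U_\R\to L_{n,\R}$ be an isometric embedding in a small fixed neighbourhood of the inclusion. Put
\[
 J_\varphi=\varphi(y_1)\varphi(y_2),\qquad e_0^\varphi=-J_\varphi\,\varphi(y_0),\qquad e_i^\varphi=\varphi(e_i)\quad(1\leq i\leq r).
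\]
Then $A_\varphi=(T_\R,J_\varphi)/T$ is an abelian variety, principally polarized by $\psi$. A fixed symplectic basis of $T$ gives it a level structure $\iota$. The $e_i^\varphi$ commute with $J_\varphi$, so they act on $\Lie A_\varphi$. Define $\nu^\varphi$ by replacing each $e_i$ in $\nu$ with $e_i^\varphi$.

\begin{lm}\label{lm:embed}
Each such $\varphi$ with $\varphi(\Lambda)\subset L_n$ determines a class $L_\varphi\in\cL_n(\Lambda)$ with $(A_\varphi,\iota,\nu^\varphi)\in\cY(L_\varphi)$. A given class arises from $O(1)$ embeddings.
\end{lm}
\begin{proof}
Extend $\varphi$ to $h\in\mathrm{SO}(L_n)(\Q)$ by Witt's theorem, and put $L_\varphi=h^{-1}\wh L_n$. Let $u$ be a product of an even number of rational vectors that lifts $h$. The abelian variety $(T_\R,J)/u^{-1}T$ is attached to $L_\varphi$. The map $u$ identifies it with $A_\varphi$ and carries $e_i$ to $e_i^\varphi$.

If $\varphi$ and $\varphi'$ give the same class, some element of $\Or(L_n)(\Z)$ carries $\varphi$ to $\varphi'$. This group acts properly discontinuously on the negative definite planes of $L_{n,\R}$. The planes spanned by $\varphi(y_1),\varphi(y_2)$ stay in a compact set, so only finitely many elements can occur.
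\end{proof}

Consider the real analytic map
\[
 \Psi(\varphi)=\Big(\frac{f_i}{f_0}(A_\varphi,\iota),\ \frac{f_i'}{f_0}(A_\varphi,\iota)(e_j^\varphi)\Big)_{1\leq i\leq w,\ 0\leq j\leq r}\in\C^{(r+2)w}.
\]
For small $P\in\Hom(U_\R,W_{w,\R})$ with adjoint $P^*$, the map
\[
 \varphi_P=(1-P^*P)^{1/2}+P
\]
is an isometric embedding.

\begin{lm}\label{lm:submersion}
The forms $f_i,f_i'$ can be chosen so that $f_0(A_0,\iota)\neq0$ and the holomorphic extension $\Psi_0$ of $P\mapsto\Psi(\varphi_P)$ is a submersion at $P=0$.
\end{lm}
\begin{proof}
To first order, $\varphi_P$ is the inclusion plus $P$. Let $\omega_1,\dots,\omega_w$ be the standard basis of $W_w$.

First let $P$ send $y_1$ to $\omega_i$ and kill $y_1^\perp$. Then $J_\varphi$ moves in the direction $\omega_iy_2$. Up to sign, the complex structure on the tangent space of the Siegel space is multiplication by $J$, which sends $\omega_iy_2$ to $-\omega_iy_1$. The $2w$ elements $\omega_iy_1,\omega_iy_2$ are linearly independent over $\R$. So the $w$ directions $\omega_iy_2$ are independent over $\C$. Choose the $f_i$ so that the differentials of the $f_i/f_0$ are independent on them.

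Next let $P$ kill $y_1$ and $y_2$. Then $A_\varphi=A_0$. As an endomorphism of $\Lie A_0$, the element $e_j^\varphi$ moves by $P(e_j)$ for $j\geq1$, and $e_0^\varphi$ moves by $-\sqrt{-1}\,P(y_0)$. Choose the $f_i'/f_0$ to restrict to a basis of the dual of $W_{w,\C}\subset\End(\Lie A_0)$.

On these $(r+2)w$ directions, the Jacobian is block triangular with invertible diagonal blocks. The conditions imposed on the forms are Zariski open and non-empty, so they can be met over $\Q$.
\end{proof}

\subsection{Distance to the zeros}

\begin{lm}\label{lm:tube}
Let $\Psi_0$ be a holomorphic submersion from a neighbourhood of $0\in\C^m$ to $\C^{m'}$. Let $\Omega\subset\R^m$ be a sufficiently small closed ball around $0$. There is a constant $c>0$ with the following property. For every non-zero polynomial $G$ of degree at most $D$, with $D\geq1$, at least half of $\Omega$, in measure, is at distance at least $c/D$ from all complex zeros of $G\circ\Psi_0$.
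\end{lm}
\begin{proof}
Rescale so that $\Omega$ is the unit ball and $\Psi_0$ is bounded on the complex ball of radius $10$. Normalize $f=G\circ\Psi_0$ to have supremum $1$ on that ball.

The set $\Psi_0(\Omega)$ is not pluripolar, because $\Omega$ is not and $\Psi_0$ is open. By the Bernstein--Walsh inequality \cite[Chapter 5]{Kl}, we have $|f(x_0)|\geq e^{-O(D)}$ for some $x_0\in\Omega$. Apply Cartan's lower bound \cite[Lecture 11]{Le} on each line through $x_0$ with a real direction. It gives a constant $C$ such that $|f|\geq e^{-CD}$ on a subset $\Omega_1\subset\Omega$ of relative measure at least $9/10$.

Let $x\in\Omega_1$ and let $\vartheta$ be a real unit vector. By Jensen's formula, $t\mapsto f(x+t\vartheta)$ has $O(D)$ zeros with $|t|\leq4$. Let $0<\tau<1$. On each real line of direction $\vartheta$, the points $x\in\Omega_1$ for which there is a zero with $|t|\leq\tau$ therefore form a set of length $O(D\tau)$. Take $\tau=c_1/D$ with $c_1$ small. By Fubini's theorem, there is a subset $\Omega_2\subset\Omega_1$, of relative measure at least $1/2$ in $\Omega$, whose points have no such zero for at least half of the directions $\vartheta$.

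Fix $x\in\Omega_2$, and expand $\log(f(x+z)/f(x))=\sum_{k\geq1}G_k(z)$ in homogeneous polynomials. The real part of the left side is at most $CD$. For the directions just described, the Borel--Carath\'eodory inequality gives $|G_k(\vartheta)|\leq2CD\tau^{-k}$. By homogeneity, this bound holds on half of the real unit ball. The Remez inequality \cite{BrG} and the Bernstein--Walsh inequality then give
\[
 |G_k(z)|\leq2CD\,(C_1|z|/\tau)^k\qquad(z\in\C^m),
\]
where $C_1$ depends only on $m$. So the series converges for $|z|<\tau/C_1$, and $f(x+z)\neq0$ there.
\end{proof}

\subsection{Non-vanishing}
We use the theorem of Mordell and Ko \cite{Ko}: a positive definite integral lattice of rank at most $5$ embeds isometrically in $\Z^8$.

\begin{prop}\label{prop:nonvanishing}
Let $\Phi\neq0$ be homogeneous of degree $D\geq1$. Let $\Lambda\subset YU$ have index $I$ in $U$, where $Y$ is an integer and $Y/D^2$ is sufficiently large in terms of $E$ and $n_0$. Then there are $\gg I^w$ classes $L\in\cL_{w+8}(\Lambda)$ such that $\Phi$ does not vanish identically on $\cY(L)$.
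\end{prop}
\begin{proof}
We have
\[
 \Phi(A_\varphi,\iota,\nu^\varphi)=f_0(A_\varphi,\iota)^D\,G(\Psi(\varphi))
\]
for a polynomial $G$ of degree at most $D$. It is non-zero because the $\nu_j$ are linearly independent. Let $\Omega_2$ be the set of real $P$ given by Lemma~\ref{lm:tube} for $G$.

The lattice $\Hom(\Lambda,W_w)$ has covolume $I^{-w}$ and contains $Y^{-1}\Hom(U,W_w)$. So $\gg I^w$ of its points $P$ lie within $O(1/Y)$ of $\Omega_2$. We complete each of them to an integral embedding.

Fix a self-adjoint $\Theta\in\End U_\R$ such that $\pair{\Theta x,x}$ is positive definite, and a large constant $C$. Choose $P_0\in Y^{-1}\End U$ nearest to $(1-P^*P-C\Theta/Y)^{1/2}$. Then
\[
 Q(x)-Q(P_0x)-Q(Px)
\]
differs from $C\pair{\Theta x,x}/Y$ by a form with coefficients $O(1/Y)$, where the implied constant is independent of $C$. So it is positive definite, with coefficients $O(C/Y)$. It is also integral on $\Lambda$. By Mordell--Ko, it equals $Q(P_1x)$ for some $P_1:\Lambda\to\Z^8$.

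Thus $\varphi=P_0+P+P_1$ is an isometric embedding with $\varphi(\Lambda)\subset L_{w+8}$, and it is within $O(Y^{-1/2})$ of $\varphi_P$. By Lemma~\ref{lm:submersion}, $\Psi(\varphi)=\Psi_0(P')$ for a complex $P'$ within $O(Y^{-1/2})$ of $P$. This $P'$ is at distance less than $c/D$ from $\Omega_2$, so $G(\Psi(\varphi))\neq0$. Distinct $P$ give distinct $\varphi$, and Lemma~\ref{lm:embed} completes the proof.
\end{proof}

\section{Proof of the main theorems}\label{s:main}

\subsection{Preliminaries}

\subsubsection{Setting}
Let the notation be as in Theorem~\ref{thmC}. Fix $0<\delta<1/100$ and put
\[
 R=X^\delta,\qquad d=r+3,\qquad j_*=d\lceil9/\delta\rceil,\qquad n_j=w+8+4(j_*-j)\quad(0\leq j\leq j_*).
\]
The integer $w$ will be chosen large in terms of $\delta$ alone. Implied constants may depend on $E$, $K$, $\delta$ and $w$. The hypotheses persist when $X$ is increased, so we may assume that $X$ is large in terms of these.

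By Serre's theorem \cite{S1}, the image of $G_K$ in $\GL(H/qH)$ contains $\SL_2(\F_q)$ for all large primes $q$. For the same primes $q\geq5$, this remains true over every quadratic extension of $K$. We may therefore assume that $K$ contains the coefficients of the $l_j$.

The asserted bound is at least $X^{1/2}$, so we may assume that $|\cP|\geq X^{1/2}$. Choose primes
\[
 N_0\in[R^3X^{1/2},2R^3X^{1/2}],\qquad N_i\in[R^3B_i,2R^3B_i]\quad(1\leq i\leq r).
\]
Remove from $\cP$ the $N_i$ and all primes up to $2R$. This discards a negligible proportion of $\cP$, and (b) still holds with two thirds in place of one half. Put
\[
 \Lambda_0=N_0V\oplus\bigoplus_{i=1}^rN_i\Z e_i,\qquad
 \nu_j=-N_0l_{j0}e_0+2\sum_{i=1}^rN_il_{ji}e_i .
\]
The index $I_0$ of $\Lambda_0$ satisfies
\begin{equation}\label{eq:I0}
 I_0=N_0^3N_1\cdots N_r\ll X^{\frac32+15\delta}B_1\cdots B_r,\qquad I_0\leq X^4 .
\end{equation}
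The $\nu_j$ are linearly independent, and the conjugates of their coefficients have absolute value at most $I_0^2$.

\subsubsection{The vectors attached to the places}
Give $\cP\times G_K$ the product $\mu$ of the counting measure and the Haar probability measure. Let $(p,\sigma)$ be a point. Conjugating $2\alpha_p$ by $\sigma$ gives an endomorphism of $E_{\sigma\fP_p}$. At each $\ell\neq p$, its matrix lies in $V\otimes\Z_\ell$ and has norm $4\deg\alpha_p$. Complete these matrices to a vector $\beta_{p,\sigma}\in\wh V$ by taking at $p$ a fixed primitive vector of the same norm. Such a vector exists because $V\otimes\Z_p$ contains a hyperbolic plane. Put
\[
 \xi_{p,\sigma}=\frac{\beta_{p,\sigma}}{N_0}+\sum_{i=1}^r\frac{k_{p,i}}{N_i}e_i\ \in\ \wh\Lambda_0^\vee .
\]
Then $Q(\xi_{p,\sigma})$ is rational, and $0<Q(\xi_{p,\sigma})\leq6R^{-6}\leq R^{-4}$.

For $\sigma=1$, this vector acts on the Lie algebra of the reduction of $A_0$ by
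\[
 \frac{2\Lie(\alpha_p)}{N_0}e_0+\sum_{i=1}^r\frac{k_{p,i}}{N_i}e_i .
\]
Since $e_0^2=-1$, its anticommutator with $\nu_j$ is
\begin{equation}\label{eq:anti}
 4\,l_j(\Lie(\alpha_p),k_p)\equiv0\pmod{\fP_p}.
\end{equation}
The $l_j$ are defined over $K$, so the anticommutator vanishes modulo $\sigma\fP_p$ for every $\sigma$.

\subsubsection{A chain of lattices}
Let $q\in[R,2R]$ be a prime. The vector $\xi_{p,\sigma}$ reduces to a linear form on $\Lambda_0/q\Lambda_0$, which we identify with
\[
 (\beta_{p,\sigma},k_p)\in V/qV\oplus\F_q^r .
\]
Call a linear form \emph{popular} if it is the reduction of $\xi_{p,\sigma}$ on a set of measure at least $q^{-6}|\cP|$.

\begin{lm}\label{lm:popular}
For some prime $q\in[R,2R]$, the popular forms span the dual of $\Lambda_0/q\Lambda_0$.
\end{lm}
\begin{proof}
To a tuple $(p_1,\dots,p_r)\in\cP^r$ attach the integer
\[
 \deg(\alpha_{p_1})\det(k_{p_1},\dots,k_{p_r}).
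\]
By (b), it is non-zero for at least a ninth of the tuples. Its absolute value is at most $2X^3$, so it then has $O(1/\delta)$ prime factors in $[R,2R]$. Hence we can choose $q$ so that it is prime to $q$ for at least a tenth of the tuples.

The set of popular forms is stable under $G_K$. There are at most $q^5$ forms in all, so at most $|\cP|/q$ primes $p$ give unpopular ones. Some tuple whose integer is prime to $q$ therefore gives only popular forms. For this tuple, $\beta_{p_1,1}$ is non-zero in $V/qV=\mathfrak{sl}_2(\F_q)$. The adjoint representation of $\SL_2(\F_q)$ is irreducible and non-trivial, so the differences $\beta_{p_1,\sigma}-\beta_{p_1,1}$ span $V/qV$. Finally, the $k_{p_i}$ span $\F_q^r$.
\end{proof}

Fix such a $q$ and a basis $\chi_1,\dots,\chi_d$ of popular forms. For $j=ad+i$ with $0\leq i<d$, put
\[
 \Lambda_j=q^a\{x\in\Lambda_0\,|\,\chi_1(x)=\dots=\chi_i(x)=0\},\qquad I_j=[U:\Lambda_j]=q^jI_0 .
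\]
Every prime factor of $I_j$ is at least $R$, and none lies in $\cP$. Moreover
\begin{equation}\label{eq:deep}
 \Lambda_{j_*}\subset YU,\qquad Y=q^{j_*/d}\geq X^9 .
\end{equation}

Let $S_j$ be the set of $(p,\sigma)$ for which $\xi_{p,\sigma}$ reduces to $\chi_{i+1}$. Then $\mu(S_j)\geq q^{-6}|\cP|$.

\begin{lm}\label{lm:xi}
For $(p,\sigma)\in S_j$, there is a positive integer $c$ prime to $p$ such that $\xi=\xi_{p,\sigma}/c$ satisfies \eqref{eq:xi} for $\Lambda=\Lambda_{j+1}$ and $\Lambda'=\Lambda_j$.
\end{lm}
\begin{proof}
The ideal $\pair{\wh\Lambda_j,\xi_{p,\sigma}}$ of $\wh\Z$ contains the positive integer $I_j^2Q(\xi_{p,\sigma})$. So it is generated by a positive integer $c$. This integer is prime to $p$, because $\beta_{p,\sigma}$ is primitive at $p$. It is exactly divisible by $q^a$, because $\chi_{i+1}$ is independent of $\chi_1,\dots,\chi_i$. The kernel of $\xi$ modulo $q$ is therefore $\wh\Lambda_{j+1}$.
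\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

\subsubsection{The auxiliary polynomial}
Consider all points of $\cY(L)$ for $L\in\cL_{n_0}(\Lambda_0)$. There are $O(I_0^{n_0+20})$ of them, by Proposition~\ref{prop:count}. By Lemmas~\ref{lm:size} and~\ref{lm:Liouville}, they are defined over one field of degree $O(I_0^8)$, and the non-zero vectors $\theta(y)$ have height $O(\log X)$. A homogeneous polynomial of degree $D$ in $(s+1)w+1$ variables has $\gg D^{(s+1)w}$ coefficients. Take
\[
 D=\Big\lceil C\,I_0^{\frac{n_0+28}{(s+1)w}}\Big\rceil
\]
with a large constant $C$. Then the number of coefficients is at least twice the number of points times the degree of the field. Siegel's lemma \cite[Theorem 2.9.19]{BG} gives a homogeneous $\Phi\neq0$ of degree $D$, with integer coefficients, that vanishes at all these points and satisfies
\[
 \log\|\Phi\|\ll D\log X .
\]
Since $n_0-w$ depends only on $\delta$, for $w$ large we have
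\begin{equation}\label{eq:D}
 D\leq I_0^{\frac1{s+1}}X^\delta\leq X^3 .
\end{equation}

Let $\cE_j\subset\cL_{n_j}(\Lambda_j)$ be the set of classes $L$ such that $\Phi$ does not vanish identically on $\cY(L)$. By construction, $\cE_0$ is empty.

\subsubsection{Extrapolation}

\begin{prop}\label{prop:step}
Suppose that $|\cP|\geq DX^{7\delta}$. There is a constant $\kappa$, depending only on $\delta$, such that for $0\leq j<j_*$,
\[
 \frac{|\cE_{j+1}|}{I_{j+1}^w}\ll X^\kappa\Big(\frac{|\cE_j|}{I_j^w}+R^{-w}\Big).
\]
\end{prop}
\begin{proof}
Let $L\in\cE_{j+1}$ be $R$-good, and choose $y\in\cY(L)$ with $\Phi(y)\neq0$. Apply Lemma~\ref{lm:Liouville} with $m=I_{j+1}$. The extension $K_m/K$ is Galois, and it is unramified at the places below the $\fP_p$. Hence
\[
 \mu\{(p,\sigma)\,|\,\Phi(y)\equiv0\bmod\sigma\fP_p\}\ll D\log X .
\]
On the other hand, $\mu(S_j)\geq2^{-6}DX^\delta$. So $\Phi(y)$ has non-zero reduction on at least half of $S_j$.

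Let $(p,\sigma)$ lie in this half, and let $\xi$ be as in Lemma~\ref{lm:xi}. Represent the class $L$ by the lattice fixed for $p$ in section~\ref{s:lat}, and let $\lambda=-b\xi+\omega$ be any admissible vector. The $\nu_i$ anticommute with $\omega$. Together with \eqref{eq:anti}, this shows that $\lambda$ satisfies the hypotheses of Lemma~\ref{lm:cong} at $\sigma\fP_p$. So $y$ has the same reduction as some $y'\in\cY(s_\lambda L^+)$. Thus $\Phi(y')\neq0$, and the class of $s_\lambda L^+$ lies in $\cE_j$.

We have shown that each $R$-good class in $\cE_{j+1}$ is an exception to Proposition~\ref{prop:descent}, with $\cE=\cE_j$, for at least half of the $(p,\sigma)\in S_j$. Averaging over $S_j$, the number of these classes is $O(|\cE_j|\,q^{n_j}I_{j+1}^5)$. Proposition~\ref{prop:count} bounds the classes that are not $R$-good. Altogether,
\[
 |\cE_{j+1}|\ll|\cE_j|\,q^{n_j}I_{j+1}^5+I_{j+1}^{n_{j+1}+21}R^{-w}.
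\]
Divide by $I_{j+1}^w=q^wI_j^w$. The assertion follows, because $n_j-w$ and $\log I_{j_*}/\log X$ are bounded in terms of $\delta$ alone.
\end{proof}

\subsubsection{Conclusion of the proof}
Choose $w$ so large that \eqref{eq:D} holds and $\delta w\geq j_*\kappa+1$. Suppose that $|\cP|\geq DX^{7\delta}$. Since $\cE_0$ is empty, Proposition~\ref{prop:step} gives
\[
 |\cE_{j_*}|\ll X^{j_*\kappa-\delta w}I_{j_*}^w\leq X^{-1}I_{j_*}^w .
\]
By \eqref{eq:deep} and \eqref{eq:D}, Proposition~\ref{prop:nonvanishing} applies to $\Lambda_{j_*}$ and gives $|\cE_{j_*}|\gg I_{j_*}^w$. This is a contradiction for large $X$. By \eqref{eq:I0} and \eqref{eq:D}, we conclude that
\[
 |\cP|<DX^{7\delta}\ll\big(X^{\frac32}B_1\cdots B_r\big)^{\frac1{s+1}}X^{16\delta}.
\]
As $\delta$ is arbitrarily small, Theorem~\ref{thmC} follows. \qed

\subsection{Proof of Theorem~\ref{thmA}}
There are $O_K(X^{1/2})$ places of norm at most $X$ whose norm is not prime. At most $[K:\Q]$ places lie above a given prime. So it suffices to bound the set $\cP$ of primes $p\leq X$ that are the norm of a place $v$ with the required property. For each $p\in\cP$, choose such a $v$ and a place $\fP_p$ above it, and put
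\[
 \alpha_p=\overline\pi_v-\pi_v=a_v-2\pi_v .
\]
This endomorphism has trace zero and degree $4p-a_v^2\in(0,4X]$. Since $\pi_v$ is inseparable, $\Lie(\alpha_p)=a_v$. We apply Theorem~\ref{thmC} with $5X$ in place of $X$.

For a fixed trace $t$, we may assume that $|t|\leq2X^{1/2}$. Take
\[
 r=s=1,\qquad k_p=1,\qquad B_1=1,\qquad l_1=z_0-tz_1 .
\]
This gives $|\cP|\ll X^{3/4+\varepsilon}$.

For a progression, we may assume that $\cT=\{t+im\,|\,0\leq i<|\cT|\}$ lies in $[-2X^{1/2},2X^{1/2}]$ and has at least two terms. If one value of $a_v$ accounts for more than half of $\cP$, the first case applies. Otherwise write $a_v=t+i_pm$, and take
\[
 r=2,\quad s=1,\quad k_p=(1,i_p),\quad(B_1,B_2)=(1,|\cT|),\quad l_1=z_0-tz_1-mz_2 .
\]
A line through the origin of $\Q^2$ contains at most one vector $(1,i)$, so (b) holds. Hence $|\cP|\ll X^{3/4+\varepsilon}|\cT|^{1/2}$. \qed

\subsection{Proof of Theorem~\ref{thmB}}
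Write $M=\Q(\sqrt{-m})$ with $m$ square-free. If $F(E,v)\cong M$, then $4\N v-a_v^2=mf_v^2$ for a non-zero integer $f_v$. So we may assume that $m\leq4X$, and then the places of non-prime norm are again negligible. Define $\cP$, $\fP_p$ and $\alpha_p$ as above. Choose the sign of $f_v$ so that $a_v\equiv f_v\sqrt{-m}\pmod{\fP_p}$. Take $r=s=2$ and
\begin{gather*}
 k_p=(a_v,f_v),\qquad(B_1,B_2)=\big(2X^{1/2},\,2(X/m)^{1/2}\big),\\
 l_1=z_0-z_1,\qquad l_2=z_1-\sqrt{-m}\,z_2 .
\end{gather*}
If $k_p$ and $k_{p'}$ are proportional, then $p/p'$ is a rational square, so $p=p'$. Thus (b) holds once $|\cP|\geq2$. Theorem~\ref{thmC} gives
\[
 |\cP|\ll\big(X^{\frac52}m^{-\frac12}\big)^{\frac13}X^\varepsilon\ll X^{\frac56+\varepsilon}|\Delta_M|^{-\frac16},
\]
as required. \qed

\end{document}
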